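# The Primes are Closed Orbits in a Three-Dimensional Continuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ring of integers of a number field $F$, completed by its Archimedean places, is often compared to a closed 3-manifold in which the primes are knots. We construct a compact metrizable space $Y_F$ of dimension three that realises this comparison. It carries a flow whose periodic orbits are the primes, with periods $\log Nw$. Its finite coverings are the unramified extensions of $F$, and it computes the étale cohomology of every torsion sheaf. Its ordinary integral cohomology is the Weil-étale cohomology conjectured by Lichtenbaum, with no truncation. In particular, its first homology is the class group and its second homology is the unit group.

All the spaces $Y_F$ are quotients of one space on which the Weil group of $\mathbb Q$ acts. The main steps are to replace the classifying spaces of Weil groups by two-dimensional continua, and to assemble these over the tree of absolute values.

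## 1. Introduction

### 1.1 Motivation from Number Theory

Let $\bar X_F$ be $\operatorname{Spec}\mathcal O_F$ together with the Archimedean places of $F$. It behaves like a complete curve, but its definition says little about how the places fit together. Ng [Ng] studied this problem for $\mathbb Q$ by dividing the space of absolute values by exponentiation. A finite place then becomes a point, while the real place becomes a non-Hausdorff interval. That paper asks for the global space, and for the arithmetic meaning of its cohomology. Behind these problems lies an older one.

**Question 1.1.** Is there a finite-dimensional topological space which contains the places of $F$, and whose topology records the arithmetic of $F$?

Three predictions describe such a space.

- Following Mazur and Mumford, it should have dimension three, with the primes as knots. Its homology in degrees 1 and 2 should give the class group and the units [Mor].
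- Following Deninger [D1], it should be compact and carry a flow. A finite place $w$ should be a closed orbit of length $\log Nw$, and an Archimedean place should be a fixed point.
- Following Lichtenbaum [L], the integral cohomology of the correct topology on $\bar X_F$ should be
$$H^0=\mathbb Z,\quad H^1=0,\quad H^2=\operatorname{Pic}^1(\bar X_F)^\vee,\quad H^3=\mu_F^\vee,\quad H^i=0\ \ (i>3).\tag{1.1}$$

Here $\operatorname{Pic}^1$ is the Arakelov class group of degree zero, $\mu_F$ is the group of roots of unity, and $\vee$ is Pontryagin duality.

### 1.2 The View from Topology

Lichtenbaum defined a topology using the Weil group, and obtained (1.1) in degrees at most 3. Flach [F] showed that its cohomology has infinite rank in even degrees $\geq4$. For totally imaginary $F$, Morin [M1] constructed complexes of étale sheaves with the expected cohomology. He pointed out that such complexes are necessary for a Weil-étale topos to exist over the étale topos.

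The closest earlier work is Clausen's [Cl]. He removes the unwanted cohomology of the Weil group by adding higher homotopy groups through an infinite Postnikov tower, and observes that this repairs Lichtenbaum's argument. The result is a condensed anima, and he asks what geometric structure it might carry. We take two ideas from his paper: the Weil group should be replaced by something two-dimensional, and at the real place this should be $\mathbb{RP}^2$. Our proofs do not use his theorems.

Among actual spaces, Kucharczyk and Scholze [KS] realise absolute Galois groups of fields containing all roots of unity. Deninger [D2] attaches flows to arithmetic schemes, but they are infinite-dimensional, and a prime gives a whole packet of orbits. In the adelic spaces of Connes and Consani [CC], a prime gives one closed orbit in a non-Hausdorff quotient. Our closed orbits are modelled on theirs and on the dictionary of [M2]. To our knowledge, no finite-dimensional space was known that meets the first and third predictions.

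Instead of dividing the tree of absolute values by exponentiation, we build a space above it. Over each absolute value we put a two-dimensional model of the corresponding Weil group. At the tip of each branch this model collapses to a circle or a point.

### 1.3 Results

**Convention 1.2.** Number fields are subfields of a fixed $\bar{\mathbb Q}$. A *compactum* is a compact metrizable space, and a *continuum* is a connected compactum. Dimension means covering dimension, and cohomology means sheaf cohomology. Unlike [Ng], we reason classically.

Write $W_F$ for the Weil group of $F$, and $W_F^1$ for the kernel of its module, so that $W_F/W_F^1=\mathbb R$.

**Theorem A.** *There is a compactum $\mathcal Y$ with a continuous action of $W_{\mathbb Q}$ such that, for every number field $F$, the space $Y_F:=W_F^1\backslash\mathcal Y$ and its residual flow have the following properties.*

1. *$Y_F$ is a continuum of dimension three.*
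2. *The non-constant periodic orbits are circles $K_w$, one for each finite place $w$. The least period of $K_w$ is $\log Nw$.*
3. *Each Archimedean place $w$ is a fixed point $K_w$. It has a neighbourhood which is a cone on $\mathbb{RP}^2$ if $w$ is real, and on $S^2$ if $w$ is complex.*
4. *The flow covers exponentiation on the tree of absolute values. The remaining fixed points form a two-dimensional continuum $Z_F$, the fibre over the trivial absolute value.*

A non-empty open set $V\subseteq\bar X_F$ is the complement of finitely many places. Let $Y_V$ be the complement of the corresponding $K_w$. Let $C_V^1$ be the group of idèle classes of norm one modulo the local units at the places of $V$.

**Theorem B.**

1. *The groups $H^i(Y_F,\mathbb Z)$ are given by (1.1). For $V\neq\bar X_F$, the groups $H^i(Y_V,\mathbb Z)$ are $\mathbb Z,\ 0,\ (C_V^1)^\vee$ for $i=0,1,2$, and vanish for $i\ge3$.*
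2. *Let $H^i_c$ be the integral cohomology with compact support of $Y_F$ minus its Archimedean points. The weights of the flow on Hecke line bundles define an isomorphism $\lambda\colon H^2_c\otimes\mathbb R\to H^1_c\otimes\mathbb R$, and*
$$\operatorname{ord}_{s=0}\zeta_F=\sum_i(-1)^i\,i\operatorname{rank}H^i_c,\qquad \zeta_F^*(0)=-\frac{|H^2_{c,\mathrm{tors}}|}{|H^3_c|\cdot|\det\lambda|}.$$

**Theorem C.** *There is a geometric morphism $\gamma$ from the topos of sheaves on $Y_F$ to the Artin–Verdier étale topos of $\bar X_F$, with the following properties.*

1. *For every discrete group $\Lambda$, principal $\Lambda$-bundles on $Y_V$ are equivalent to continuous homomorphisms $\pi_1^{\text{ét}}(V)\to\Lambda$. In particular, finite coverings of $Y_V$ correspond to finite étale coverings of $V$.*
2. *For every torsion sheaf $\mathcal F$, the map $H^*_{\text{ét}}(\bar X_F,\mathcal F)\to H^*(Y_F,\gamma^*\mathcal F)$ is an isomorphism.*
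3. *For every constructible sheaf $\mathcal F$, torsion or not, $H^i(Y_F,\gamma^*\mathcal F)$ is finitely generated and vanishes for $i>3$.*

Thus, for integral coefficients, a Weil-étale topos over the étale topos can be taken to be an ordinary topological space.

**Corollary D.** *In Steenrod homology, $H_1(Y_F)\cong\operatorname{Cl}_F$ and $H_2(Y_F)\cong\mathcal O_F^\times$. The space $Y_{\mathbb Q}$ has the shape of the suspension of $\mathbb{RP}^2$.*

The construction involves choices. It does not produce Deninger's foliation or Lichtenbaum's sheaf of real-valued functions, and Deninger's picture has no stationary fibre $Z_F$. We return to these points in Section 7.

## 2. Preliminaries

### 2.1 Weil Groups

Put $W=W_{\mathbb Q}$, and write $\mathbb T$ for the circle group. Let $C_F$ be the idèle class group, and $U_w$ the maximal compact subgroup of $F_w^\times$. Homomorphisms are always continuous.

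**Fact 2.1** ([T, §1], [L, §3]).

1. $W$ is locally compact and second countable. It surjects onto $G_{\mathbb Q}$ with connected kernel, and $W_F$ is the preimage of $G_F$. We have $W_F^{\rm ab}=C_F$, and inclusions of Weil groups induce norm maps.
2. The module $\|\cdot\|\colon W\to\mathbb R_{>0}$ has compact kernel $W^1$, and it induces the idèle norm on each $C_F$. There is a direct product decomposition $W=W^1\times\mathbb R$ with $\log\|t\|=t$.
3. For each place $v$ of $\mathbb Q$ there is a module-preserving map $\theta_v\colon W_v\to W$ from the local Weil group. The places $w\mid v$ of $F$ correspond to the double cosets $W_F\,g\,\theta_v(W_v)$. The Weil group of $F_w$ is
$$W_w=\{a\in W_v: g\theta_v(a)g^{-1}\in W_F\}.$$
The map $\theta_w=g\theta_vg^{-1}\colon W_w\to W_F$ induces $F_w^\times\to C_F$ on abelianisations.
4. The kernel $W_w^1$ of the local module is compact, and maps onto an inertia group at $w$. The group $\log\|W_w\|$ is $\mathbb Z\log Nw$ for finite $w$, and $\mathbb R$ otherwise.
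5. A homomorphism from $W$ to a Lie group kills $\theta_p(W_p^1)$ for almost all primes $p$.

By definition $C_V^1$ is the cokernel of $\prod_{w\in V}U_w\to C_F^1$, and $\operatorname{Pic}^1(\bar X_F)=C^1_{\bar X_F}$. Let $\Sigma$ be the set of Archimedean places, $\mathbb R^\Sigma_0$ the vectors of sum zero, and $\ell$ the logarithmic embedding of the units. There is an exact sequence, compatible with norms,
$$0\to\mathbb R_0^\Sigma/\ell(\mathcal O_F^\times)\to\operatorname{Pic}^1(\bar X_F)\to\operatorname{Cl}_F\to0.\tag{2.1}$$

The main arithmetic input is Rajan's extension of a theorem of Tate.

**Theorem 2.2** ([R, Theorem 2]). *Let $k$ be a local or global field, and $M$ a lattice with an action of a finite quotient of $G_k$. Then the measurable cohomology group $H^2(W_k,M\otimes\mathbb C^\times)$ vanishes.*

Recall that measurable $H^2$ classifies extensions of second countable locally compact groups [Moo]. For a Lie group with discrete coefficients, measurable cohomology is the cohomology of the classifying space [Wi, Theorem 4].

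### 2.2 Compacta

**Fact 2.3** (see [B1], [B2], [E]).

1. Cohomology with constant coefficients turns inverse limits of compacta into direct limits. The same holds for the groupoid of principal bundles with a given discrete structure group.
2. Having dimension $\le k$ is preserved by inverse limits of compacta, and by countable unions of closed subsets of a metrizable space. A compactum of dimension $\le k$ has no sheaf cohomology above degree $k$.
3. A map from a compactum of dimension $\le k$ to a CW complex can be deformed into the $k$-skeleton, without moving the points already sent there.
4. A free action of a compact Lie group on a metrizable space defines a principal bundle.

Item 3 follows cell by cell from Alexandroff's theorem on extending maps to spheres. We also use that $H_c^*(Z\times[0,\infty),\mathbb Z)=0$ for every compactum $Z$.

### 2.3 The Artin–Verdier Topos

We follow the standard definition; see [M1]. A connected étale $\bar X_F$-scheme is a non-empty open set $V\subseteq\bar X_L$, where $L/F$ is finite and unramified at every place of $V$. A complex place above a real place counts as ramified. Coverings are the jointly surjective families.

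A geometric point $x$ is either the generic point $\eta$ or a place of $\bar{\mathbb Q}$. Write $I_x\subseteq G_F$ for its inertia group, with $I_\eta=1$. The fibre of $V$ over $x$ is
$$\{\sigma G_L\in G_F/G_L:\ (\sigma^{-1}x)|_L\in V\}.\tag{2.2}$$
An abelian sheaf is *constructible* if its stalks are finitely generated and it is locally constant on a non-empty open set.

## 3. One Place at a Time

In this section $J$ is either a local Weil group $W_v$, or the group $W^1$, which we attach to the trivial place. If a group $J'$ acts on a space $E$ and $\chi$ is a character of $J'$, put $L_\chi=J'\backslash(E\times\mathbb C)$.

**Definition 3.1.** A *two-dimensional model* of $J$ is a locally compact metrizable space $E$ with a free proper $J$-action, such that $J\backslash E$ is a compactum of dimension $\le2$. For every open subgroup $J'$ of finite index, we require the following of $Z'=J'\backslash E$.

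- **(M1)** For every discrete group $\Lambda$, the groupoid of homomorphisms $J'\to\Lambda$ and conjugations is equivalent, by passing to associated bundles, to the groupoid of principal $\Lambda$-bundles on $Z'$. In particular, $Z'$ is connected and $H^1(Z',\mathbb Z)=\operatorname{Hom}(J',\mathbb Z)$.
- **(M2)** The map $\chi\mapsto c_1(L_\chi)$ induces an isomorphism $\operatorname{Hom}(J',\mathbb T)/\operatorname{Hom}(J',\mathbb R)\cong H^2(Z',\mathbb Z)$.

The group in (M2) is $(C_F^1)^\vee$ for $J'=W_F^1$, and $U_w^\vee$ for $J'=W_w$.

**Theorem 3.2.** *Each of the groups $W^1$ and $W_v$ has a two-dimensional model.*

### 3.1 The Archimedean Place

As in [Cl], let $W_{\mathbb R}=\mathbb C^\times\cup j\mathbb C^\times$ act on the non-zero quaternions. The quotients by $\mathbb C^\times$ and by $W_{\mathbb R}$ are $S^2$ and $\mathbb{RP}^2$, so (M1) holds.

The character $z/|z|$ gives a Hopf bundle, which generates $H^2(S^2,\mathbb Z)$. The sign character gives the complexification of the non-trivial real line bundle on $\mathbb{RP}^2$, which generates $H^2(\mathbb{RP}^2,\mathbb Z)=\mathbb Z/2$. Hence (M2) holds.

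### 3.2 The Trivial and Non-Archimedean Places

We take the 2-skeleta of a tower of classifying spaces. Each skeleton has too much $H^2$, and we choose the bonding maps so that the excess disappears in the limit. Step 2 is an instance of the usual modification of cells in obstruction theory.

*Proof of Theorem 3.2 for $J=W^1$ and $J=W_p$.*

*Step 0: Setup.* Choose decreasing compact normal subgroups $N_n$ with trivial intersection, and finite quotients $\Gamma_n$ of $J_n=J/N_n$, as follows.

- For $J=W^1$, let $J_n$ be a compact Lie group and $\Gamma_n=\pi_0(J_n)$.
- For $J=W_p$, take a decreasing cofinal sequence $J^{(n)}$ of open normal subgroups of finite index. Put $N_n=J^{(n)}\cap W_p^1$ and $\Gamma_n=J/J^{(n)}$. Then $J_n$ is discrete and virtually cyclic.

Every open subgroup of finite index contains $\ker(J\to\Gamma_n)$ for large $n$. Since Lie groups have no small subgroups, a homomorphism from such a subgroup to a Lie group kills $N_n$ for large $n$.

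Let $\tilde B_n\to B_n$ be a universal $J_n$-bundle over a CW complex with finite skeleta. Let $E_n$ be its restriction to the 2-skeleton $B_n^{(2)}$.

*Step 1: Degree three dies.* We claim that, for a $\Gamma_n$-lattice $M$, the map $H^3(B_n,M)\to H^3(B_m,M)$ is zero for large $m$. The source is finitely generated, so it suffices to kill one class $x$.

We have $H^3(J_n,M\otimes\mathbb R)=0$, because $J_n$ is compact or virtually cyclic. Thus $x$ is the Bockstein of the class of an extension of Lie groups
$$1\to M\otimes\mathbb T\to\tilde J_n\to J_n\to1.$$
The module $M\otimes\mathbb T$ is a direct factor of $M\otimes\mathbb C^\times$. By Theorem 2.2, the map $J\to J_n$ lifts to $\tilde J_n$. For $J=W^1$, we apply that theorem to $W\to W^1\to J_n$ and restrict. The lift kills some $N_m$. Hence the extension splits over $J_m$, and $x$ dies in $B_m$.

*Step 2: Choosing the bonding maps.* Let $\mathsf C_*$ be the cellular chain complex of the $\Gamma_n$-cover of $B_n$. Apply Step 1 to the lattice $M=\partial\mathsf C_3\subseteq\mathsf C_2$, and fix a suitable $m>n$. Let $\varphi\colon B_m\to B_n$ be a cellular map classifying the induced $J_n$-bundle. Let $\mathsf C'_*$ be the chain complex of the $\Gamma_n$-cover of $B_m$.

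The map $\partial\colon\mathsf C_3\to M$ is a 3-cocycle, so its pullback $\partial\varphi_3=\varphi_2\partial$ is a coboundary. That is, $\varphi_2\partial=u\partial$ for an equivariant map $u\colon\mathsf C_2'\to M$.

For each 2-cell $e$ of $B_m$, with a chosen lift, $u(e)$ is a combination of boundaries of 3-cells. It is therefore represented by a sphere in $B_n^{(2)}$ that is null-homotopic in $B_n$. Subtract this sphere from $\varphi$ on $e$. By homotopy extension we get a cellular map $\varphi'\simeq\varphi$ with $\varphi'_2=\varphi_2-u$. Hence
$$\varphi_2'\,\partial=0\quad\text{on }\mathsf C_3'.\tag{3.1}$$
The map $\varphi'$ still classifies the induced bundle. It is thus covered by an equivariant map $\tilde B_m\to\tilde B_n$, which restricts to $b\colon E_m\to E_n$. After passing to a subsequence, we may assume $m=n+1$ for every $n$.

*Step 3: The limit.* Put $E=\varprojlim E_n$. The maps $b$ are proper, because each $E_n$ is a proper cocompact $J$-space. So $E$ is locally compact and the action on it is proper. The action is free since $\bigcap N_n=1$.

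Each fibre of $E\to\varprojlim B_n^{(2)}$ is a limit of $J_n$-torsors along surjections, and so is a single $J$-orbit. Hence $J\backslash E=\varprojlim B_n^{(2)}$ is a compactum of dimension $\le2$.

*Step 4: Verifying (M1) and (M2).* Fix $J'$. For large $n$, the space $B_n'=J'\backslash\tilde B_n$ is a quotient of the $\Gamma_n$-cover of $B_n$, and it classifies $J'/N_n$. We have $J'\backslash E=\varprojlim B_n'^{(2)}$. Passing to a 2-skeleton does not change $\pi_1$, so Fact 2.3(1) gives (M1).

The restriction $H^2(B_n',\mathbb Z)\to H^2(B_n'^{(2)},\mathbb Z)$ is injective. By (3.1), every 2-cochain on $B_n'$ pulls back to a cocycle on $B_{n+1}'$. Therefore
$$H^2(J'\backslash E,\mathbb Z)=\varinjlim H^2(B_n'^{(2)},\mathbb Z)=\varinjlim H^2(B_n',\mathbb Z).$$
For a compact Lie group or a virtually cyclic group, the Chern class identifies $H^2$ of the classifying space with the characters modulo those lifting to $\mathbb R$. Taking the limit gives (M2). ∎

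From now on $E=\varprojlim E_n$ denotes this model of $W^1$, and $E_v$ denotes a model of $W_v$. We write $b$ for any composite of bonding maps. The following property will let us attach the local models to $E$.

**Lemma 3.3 (Mapping Lemma).** *Let $S$ be a compactum with a free $W^1$-action, whose orbit space has dimension $\le2$.*

1. *For every $n$ there is an equivariant map $S\to E_n$.*
2. *Any two equivariant maps $S\to E_{n+1}$ become equivariantly homotopic in $E_n$.*

*Proof.* For (1), classify the principal bundle $N_n\backslash S$, and deform the classifying map into the 2-skeleton by Fact 2.3(3).

For (2), we first extend $b\colon E_{n+1}\to E_n$ equivariantly over the part of $\tilde B_{n+1}$ above the 3-skeleton. Trivialise the bundle over a 3-cell. The obstruction is then a class in $\pi_2(E_n)$. This group injects into $\pi_2(B_n^{(2)})$, since $\pi_2$ of a Lie group vanishes. The $\Gamma_n$-cover of $B_n^{(2)}$ is its universal cover, so the class is zero by (3.1) and the Hurewicz theorem.

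Now the two given maps are equivariantly homotopic in the universal bundle $\tilde B_{n+1}$. The space $(W^1\backslash S)\times[0,1]$ has dimension $\le3$. By Fact 2.3(3) and the covering homotopy theorem, we may move the homotopy above the 3-skeleton while fixing its ends. Compose it with the extension of $b$. ∎

## 4. The Global Picture

### 4.1 The Tube around a Place

**Construction 4.1.** For a place $v$ of $\mathbb Q$, put
$$P_v=W\times_{W_v}E_v,\qquad \Omega_v=W/\theta_v(W_v),$$
and let $\kappa\colon P_v\to\Omega_v$ be the projection. The subgroup $\theta_v(W_v)$ is closed and cocompact by Fact 2.1, so $\Omega_v$ is a compactum.

The principal $\mathbb R$-bundle $W^1\backslash P_v\to W_v\backslash E_v$ has a section. Hence there is a *height* $h\colon P_v\to\mathbb R$ with $h(gx)=h(x)+\log\|g\|$. The slice $S_v=h^{-1}(0)$ satisfies the hypotheses of Lemma 3.3. The flow identifies $P_v$ with $S_v\times\mathbb R$.

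The *tube* is $\mathcal T_v=P_v\sqcup\Omega_v$. We topologise it as a closed subspace of the product of $\Omega_v$ with the open cone $S_v\times(-\infty,\infty]/S_v\times\{\infty\}$. Here $P_v$ is embedded as the graph of $\kappa$, and $\Omega_v$ lies over the apex.

Thus points $x_j\in P_v$ converge to $o\in\Omega_v$ exactly when $h(x_j)\to\infty$ and $\kappa(x_j)\to o$. The group $W$ acts continuously on $\mathcal T_v$. The map $\kappa$ extends to a retraction onto $\Omega_v$, and $h$ extends to a proper map to $(-\infty,\infty]$.

**Observation 4.2.** *The quotient $W_F^1\backslash\mathcal T_v$ is the disjoint union, over $w\mid v$, of spaces*
$$T_w=(Z_w\times\mathbb R)\sqcup K_w,\qquad Z_w=W_w\backslash E_v,\quad K_w=\mathbb R/\log\|W_w\|.$$
*The flow is translation on both pieces. Moreover, the following hold on each slice $Z_w\times\{a\}$.*

1. *If $\rho$ is a homomorphism from $W_F$ to $\mathbb T$ or to a discrete group, its associated bundle restricts to the bundle associated to $\rho\theta_w$.*
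2. *For finite $w$, the pullback by $\kappa$ of the universal cover of $K_w$ is, up to sign, the covering associated to the valuation $W_w\to\mathbb Z$.*

*Proof.* Decomposing $W$ into double cosets gives isomorphisms of $W_F$-spaces
$$P_v=\bigsqcup_w W_F\times_{W_w}E_v,\qquad \Omega_v=\bigsqcup_w W_F/\theta_w(W_w).$$
The first gives (1). Dividing by $W_F^1$ turns the $w$-component of $\kappa$ into the projection
$$\mathbb R\times_{W_w}E_v\to\mathbb R/\log\|W_w\|.$$
The height identifies its source with $Z_w\times\mathbb R$. The pullback of the universal cover of $K_w$ is $\mathbb R\times(W_w^1\backslash E_v)$, which gives (2). ∎

### 4.2 Large Primes Move Slowly

The circles $K_w$ must accumulate somewhere in a compact space. We will make them accumulate on $E$, where the flow is stationary. This is possible because a Frobenius element moves points a bounded distance, while the period $\log p$ tends to infinity.

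Choose $W^1$-invariant metrics $d_n$ on the $E_n$ such that the maps $b$ do not increase distances. Reindex the tower after prefixing two one-point spaces $E_0$ and $E_1$. Lemma 3.3 remains true.

**Lemma 4.3.** *Fix $n$ and $\varepsilon>0$. For almost all primes $p$, there is a $W^1$-equivariant map $\alpha\colon\Omega_p\to E_n$ such that*
$$d_n(\alpha(t\cdot o),\alpha(o))\le\varepsilon\qquad(o\in\Omega_p,\ |t|\le1).$$

*Proof.* The space $E_n$ is compact, connected and locally path connected. Cover it by $k$ path connected open sets of diameter $\le\varepsilon/2$. Any two points are then joined by a concatenation of $k$ paths of diameter $\le\varepsilon/2$.

For almost all $p$, we have $\log p\ge k$ and $\theta_p(W_p^1)$ acts trivially on $E_n$. Choose $\sigma\in W_p$ of module $p$, and write $\theta_p(\sigma)=(u,\log p)\in W^1\times\mathbb R$.

Choose a concatenation $\beta\colon[0,\log p]\to E_n$ as above from some point $e$ to $u^{-1}e$, spending time at least 1 on each piece. Extend it to $\mathbb R$ by $\beta(s+\log p)=u^{-1}\beta(s)$. The map $(g,s)\mapsto g\beta(s)$ is invariant under right multiplication by $\theta_p(W_p)$, so it defines $\alpha$. A time interval of length 1 is covered by two adjacent pieces, which gives the estimate. ∎

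### 4.3 Assembling the Tubes

Put $\mathcal T=\bigsqcup_v\mathcal T_v$. We compactify it by adding $E$.

*Step 1: Levels.* By Lemma 4.3 and a diagonal choice, there are integers $m(v)\ge0$ tending to infinity, and $W^1$-equivariant maps
$$\alpha_v\colon\Omega_v\to E_{m(v)+1},$$
which move by at most $2^{-m(v)}$ in unit time. The value $m(v)=0$ is always available, since $E_1$ is a point.

Fix $v$ and write $m=m(v)$. Put $f_m=\alpha_v\kappa|_{S_v}$. For $k>m$, choose equivariant maps $f_k\colon S_v\to E_{k+1}$ by Lemma 3.3(1). For $k\ge m$, Lemma 3.3(2) gives an equivariant homotopy $\Phi_k$ in $E_k$ from $bf_k$ to $bf_{k+1}$.

Choose $0=t_m<t_{m+1}<\cdots$ with gaps at least 1, and stretch $\Phi_k$ over $[t_k,t_{k+1}]$. By uniform continuity, we can take the gaps so large that $\Phi_k$ moves by at most $2^{-k}$ in unit time.

Now divide $\mathcal T_v$ into closed pieces.

- The piece $\{h\ge0\}$ has *level* $m$. Map it to $E_m$ by $b\alpha_v\kappa$.
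- For $k\ge m$, the piece $\{-t_{k+1}\le h\le-t_k\}$ has level $k$. Map it to $E_k$ by $(y,s)\mapsto\Phi_k(y,-s)$, where $y\in S_v$.

*Step 2: Coordinates at infinity.* Let $\mathcal D_n\subseteq\mathcal T$ be the union of all pieces of level $\ge n$. It is closed, its complement is relatively compact, and its interior contains $\mathcal D_{n+1}$. Each compact set misses $\mathcal D_n$ for large $n$.

The maps of Step 1, composed with $b$, agree on overlaps. They define continuous $W^1$-equivariant maps
$$r_n\colon\mathcal D_n\to E_n,\qquad br_{n+1}=r_n\ \text{ on }\mathcal D_{n+1}.$$
An orbit segment of length $\le1$ starting in $\mathcal D_{k+1}$ lies in two adjacent pieces of level $\ge k$. Therefore
$$d_n(r_n(t\cdot x),r_n(x))\le2^{1-k}\qquad(x\in\mathcal D_{k+1},\ k\ge n,\ |t|\le1).\tag{4.1}$$

*Step 3: The topology.* Put $\mathcal Y=\mathcal T\sqcup E$, and let $r_n$ be the projection on $E$. Choose continuous $W^1$-invariant functions $\psi_n\colon\mathcal T\to[0,1]$ supported in $\mathcal D_n$ and equal to 1 on $\mathcal D_{n+1}$. Set $\psi_n=1$ on $E$. Give $\mathcal Y$ the topology induced by the injection
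$$\mathcal Y\longrightarrow\mathcal T^+\times\prod_n\operatorname{Cone}(E_n).$$
Its first coordinate collapses $E$ to the point at infinity of the one-point compactification $\mathcal T^+$. Its other coordinates are $(\psi_n,r_n)$, with $\psi_n=0$ corresponding to the apex.

Then $\mathcal T$ is open in $\mathcal Y$ with its own topology. A sequence $x_j$ converges to $e\in E$ exactly when it leaves every compact subset of $\mathcal T$ and $r_n(x_j)\to r_n(e)$ for all $n$. A diagonal argument shows that every sequence has a convergent subsequence. So $\mathcal Y$ is a compactum, and $W^1$ acts continuously on it.

*Step 4: The flow.* Let $\mathbb R$ act trivially on $E$. Suppose $x_j\to e\in E$ and $|t_j|\le1$. Then $t_j\cdot x_j$ also leaves every compact subset of $\mathcal T$, and (4.1) shows that it converges to $e$. Thus the flow is continuous, and $\mathcal Y$ is a $W$-space.

*Proof of Theorem A.* Put $Z_F=W_F^1\backslash E$. Then
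$$Y_F=Z_F\sqcup\bigsqcup_wT_w,$$
with $Z_F$ closed and each $T_w$ open. Observation 4.2 and Section 3.1 give (2) and (3).

For (4), the tree of absolute values is the one-point compactification of $\bigsqcup_w(-\infty,\infty]$. The point $s$ on the branch $w$ represents $|\cdot|_w^{\exp s}$, and the added point is the trivial absolute value. This is the Berkovich spectrum of $\mathcal O_F$ with its Archimedean branches prolonged. The height is proper, so it extends to an equivariant map from $Y_F$ to this tree. The central fibre is $Z_F$, which has dimension two by (M2).

Finally, $Y_F$ is the countable union of the compacta $Z_F$, $K_w$ and $Z_w\times[-k,k]$. Hence $\dim Y_F\le3$. Section 5 shows that $H^0(Y_F,\mathbb Z)=\mathbb Z$ and $H^3(Y_F,\mathbb Z)\neq0$, which completes (1). ∎

## 5. Integral Cohomology

All coefficients in this section are $\mathbb Z$.

*Proof of Theorem B(1).*

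*Step 1: One tube.* Let $T_w^{\ge a}$ be the compact part of $T_w$ where $h\ge a$. Removing $K_w$ from it leaves $Z_w\times[a,\infty)$. Hence $\kappa^*\colon H^*(K_w)\to H^*(T_w^{\ge a})$ is an isomorphism. Similarly, since $H_c^*(Z_w\times(-\infty,a])=0$, we have
$$H_c^*(T_w)=H^*(T_w^{\ge a},Z_w\times\{a\}).$$
By (M1) and Observation 4.2(2), the map $\kappa^*\colon H^i(K_w)\to H^i(Z_w)$ is bijective for $i=0,1$. Also $H^2(K_w)=0$. So $H_c^*(T_w)$ is concentrated in degree 3, and the coboundary gives
$$H_c^3(T_w)\cong H^2(Z_w)=U_w^\vee.$$

*Step 2: All the tubes.* The space $Y_V$ deformation retracts onto the compactum obtained by discarding $\{h>0\}$ from the finitely many tubes with $w\notin V$. In this compactum, the complement of $Z_F$ consists of the tubes $T_w$ with $w\in V$ and finitely many spaces $Z_w\times(-\infty,0]$. The latter have no cohomology with compact support.

The cohomology of $Z_F$ is $\mathbb Z,\ 0,\ (C_F^1)^\vee$ in degrees $0,1,2$. The long exact sequence therefore gives $H^0(Y_V)=\mathbb Z$, $H^1(Y_V)=0$, vanishing above degree 3, and
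$$0\to H^2(Y_V)\to(C_F^1)^\vee\xrightarrow{\ \delta\ }\bigoplus_{w\in V}U_w^\vee\to H^3(Y_V)\to0.\tag{5.1}$$

*Step 3: The boundary map.* Fix $w$ and consider the closed set $A=Z_F\cup(Z_w\times(-\infty,a])$. Restriction $H^*(A)\to H^*(Z_F)$ is an isomorphism. By naturality and excision, the $w$-component of $\delta$ is computed by extending a class to $A$ and restricting it to $Z_w\times\{a\}$.

Let $\chi$ be a character of $W_F^1$, extended in any way to $W_F$. The group $W_F^1$ acts freely above $A$, so $L_\chi$ is a line bundle on $A$. Its Chern class is the required extension. By Observation 4.2(1), it restricts on the slice to the class of $\chi\theta_w$. Thus $\delta$ is the Pontryagin dual of the natural map
$$\prod_{w\in V}U_w\longrightarrow C_F^1.$$

*Step 4: Finish.* The cokernel of this map is $C_V^1$. Its kernel consists of the $x\in F^\times$ with $|x|_w=1$ for $w\in V$ and $x=1$ in $F_w$ for $w\notin V$. The kernel is therefore $\mu_F$ if $V=\bar X_F$, and trivial otherwise. Dualising proves the result. ∎

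**Remark 5.1.** The map $Y_L\to Y_F$ respects the sequence (5.1), and acts on its middle terms by restricting characters. The induced maps on $H^2$ and $H^3$ are therefore dual to the norm maps on $\operatorname{Pic}^1$ and on roots of unity.

*Proof of Theorem B(2).* Removing the Archimedean points gives
$$H_c^0=0,\qquad H_c^1=\mathbb Z^\Sigma/\mathbb Z,\qquad H_c^i=H^i(Y_F)\quad(i\ge2).$$

A class in $H_c^2$ is a character of $\operatorname{Pic}^1(\bar X_F)$. Extend it to a character $\chi$ of $W_F$. The stabilisers in $W_F^1$ of points of $\mathcal Y$ are trivial or conjugate to some $\theta_w(W_w^1)$, so $\chi$ kills them. Hence $L_\chi$ is a line bundle on all of $Y_F$. We call it a *Hecke line bundle*. The diagonal action of $\mathbb R\subseteq W_F$ lifts the flow to it.

At an Archimedean point $w$, time $t$ acts on the fibre by $\chi\theta_w(a)$, for any $a\in W_w$ with $\log\|a\|=t$. This scalar is $e^{2\pi i\lambda_wt}$, where
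$$\chi(x)=e^{2\pi i\lambda_w\log|x|_w}\qquad(x\in F_w^\times)$$
and $|\cdot|_w$ is the normalised absolute value. Changing the extension $\chi$ adds a constant to the vector $(\lambda_w)$. So the weights define a homomorphism
$$\lambda\colon H_c^2\to\mathbb R^\Sigma/\mathbb R=H_c^1\otimes\mathbb R.$$

This map restricts $\chi$ to the torus in (2.1). Its kernel is thus $\operatorname{Cl}_F^\vee$, and its image is the lattice dual to $\ell(\mathcal O_F^\times)$. It follows that $|\det\lambda|=1/R_F$ in integral bases, where $R_F$ is the regulator. Both $H_c^1$ and $H_c^2$ have rank $|\Sigma|-1$.

The two formulas now follow from the classical facts $\operatorname{ord}_{s=0}\zeta_F=|\Sigma|-1$ and $\zeta_F^*(0)=-|\operatorname{Cl}_F|R_F/|\mu_F|$. ∎

## 6. Comparison with the Étale Topos

### 6.1 The Geometric Morphism

Let $\bar Y$ be the quotient of $\mathcal Y$ by the kernel of $W^1\to G_{\mathbb Q}$, so that $Y_L=G_L\backslash\bar Y$ for every $L$. Define an equivariant map $q$ from $\bar Y$ to the set of geometric points. It sends the image of $g\theta_v(W_v)\in\Omega_v$ to the $g$-translate of the place of $\bar{\mathbb Q}$ fixed by $\theta_v$. It sends all other points to $\eta$. By Fact 2.1(4),
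$$\text{the stabiliser of }y\in\bar Y\text{ in }G_F\text{ is }I_{q(y)}.\tag{6.1}$$

Let $V\subseteq\bar X_L$ be étale over $\bar X_F$, and let $y\in\bar Y$ lie above $Y_V$. By (6.1), its stabiliser in $G_F$ lies in $G_L$. The compact sets $G_Ly$ and $(G_F\setminus G_L)y$ are therefore disjoint. So $y$ has a $G_L$-invariant open neighbourhood disjoint from its translates by $G_F\setminus G_L$. Hence $Y_V\to Y_F$ is a local homeomorphism.

For any $y\in\bar Y$, the fibre of $Y_V$ over the image of $y$ is the set (2.2) with $x=q(y)$. The functor $V\mapsto Y_V$ thus preserves finite limits and coverings, as one checks on fibres. It defines a geometric morphism $\gamma$ with
$$(\gamma^*\mathcal F)_y=\mathcal F_{q(y)}.$$

Theorem B(1) now describes the direct image of $\mathbb Z$. We have $\gamma_*\mathbb Z=\mathbb Z$, the sheaf $R^2\gamma_*\mathbb Z$ is associated to $V\mapsto(C_V^1)^\vee$, and all other $R^i\gamma_*\mathbb Z$ vanish.

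### 6.2 Coverings

*Proof of Theorem C(1).* A homomorphism $\rho\colon\pi_1^{\text{ét}}(V)\to\Lambda$ has finite image. It gives a connected Galois covering $V'\to V$, and hence a bundle $\mathcal B_\rho$ on $Y_V$. This functor is fully faithful, because every $Y_{V'}$ is connected.

Conversely, let $\mathcal B$ be a principal $\Lambda$-bundle on $Y_V$. By (M1), its restriction to $Z_F$ is associated to a homomorphism $\rho\colon G_F\to\Lambda$. The bundle $\mathcal B_\rho$ is defined away from the finitely many $K_w$ at which $\rho$ ramifies.

The isomorphism $\mathcal B\cong\mathcal B_\rho$ over $Z_F$ extends to a neighbourhood of $Z_F$. This neighbourhood contains almost every tube, and it contains $Z_w\times(-\infty,a]$ for some $a$ in each remaining tube. By homotopy invariance, the isomorphism extends over $Z_w\times\mathbb R$ in those tubes as well.

Let $w\in V$ be one of the remaining places. The bundles $\mathcal B$ and $\kappa^*(\mathcal B|_{K_w})$ agree on $K_w$, and so are isomorphic on $T_w^{\ge a}$ for large $a$. Restrict to the slice at $a$. Then (M1) and Observation 4.2 show that $\rho\theta_w$ kills $W_w^1$. Thus $\rho$ is unramified at $w$.

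After enlarging $a$, both $\mathcal B$ and $\mathcal B_\rho$ are pulled back from $K_w$ over $T_w^{\ge a}$. Pullback from $K_w$ to the slice is fully faithful, by (M1) and the surjectivity of $W_w\to\pi_1(K_w)$. Hence the isomorphism extends across $K_w$. ∎

### 6.3 Constructible Sheaves

**Lemma 6.1.** *Let $A$ be a finite abelian group and $i>0$. Every class in $H^i(Y_F,A)$ dies in $H^i(Y_L,A)$ for some finite extension $L/F$.*

*Proof.* By the Bockstein sequences, it suffices to show that $\varinjlim_LH^2(Y_L,\mathbb Z)$ is uniquely divisible and that $\varinjlim_LH^3(Y_L,\mathbb Z)=0$.

*Step 1: Small norms.* Given $L$ and $n$, we find $L'/L$ with
$$N_{L'/L}(\mathcal O_{L'}^\times)\subseteq(\mathcal O_L^\times)^n.\tag{6.2}$$
By Chevalley's theorem [Ch], there is a non-zero ideal $\mathfrak m$ such that every unit congruent to 1 modulo $\mathfrak m$ is an $n$-th power. For each $w\mid\mathfrak m$, local class field theory gives a finite abelian extension of $L_w$ whose norms of units are congruent to 1 modulo $\mathfrak m$.

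By Krasner's lemma, there is a finite Galois extension $L'/L$ whose completions contain these local extensions. A global norm is the product of the local norms above $w$, so (6.2) holds.

*Step 2: The limit.* By (2.1) and Remark 5.1, we have exact sequences
$$0\to\operatorname{Cl}_L^\vee\to H^2(Y_L,\mathbb Z)\to\operatorname{Hom}(\mathcal O_L^\times,\mathbb Z)\to0,$$
with transition maps dual to norms. The left term dies in the Hilbert class field. The limit of the right terms is torsion-free, and is divisible by (6.2). Finally, (6.2) with $n=|\mu_L|$ gives $N_{L'/L}(\mu_{L'})=1$. So $H^3$ dies as well. ∎

*Proof of Theorem C(2) and C(3).* We use the familiar dévissage from the proof of proper base change. Put $R^i(\mathcal F)=H^i(Y_F,\gamma^*\mathcal F)$. This is a $\delta$-functor. It commutes with filtered colimits, because $Y_F$ is compact.

*Step 1: Elementary sheaves.* Call a sheaf *elementary* if it is a finite direct sum of sheaves $\pi_*A$. Here $A$ is a finitely generated constant group, and $\pi$ is one of the following:

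- a map $\bar X_L\to\bar X_F$;
- the inclusion of a place $w$, preceded, if $w$ is finite, by a residue field extension of some degree $f$.

In the first case, the stalk of $\pi_*A$ at $q(y)$ is the group of functions $I_{q(y)}\backslash G_F/G_L\to A$. By (6.1), this double coset space is the fibre of $Y_L\to Y_F$ at the image of $y$. So $\gamma^*\pi_*A$ is the direct image of $A$ under that finite map, and $R^i(\pi_*A)=H^i(Y_L,A)$.

In the second case, $R^i(\pi_*A)$ is the cohomology of a point, or of the connected $f$-fold cover of $K_w$. In both cases it is finitely generated, and the comparison map is bijective in degree zero.

Every constructible $\mathcal F$ embeds in an elementary sheaf. Indeed, choose $L$ so that $G_L$ acts trivially on $A=\mathcal F_\eta$. The natural map $\mathcal F\to\pi_*A$ is injective away from finitely many places. At each of those places, embed the stalk in an induced module. The cokernel of the resulting embedding is constructible. If $n$ kills $\mathcal F$, we may take the elementary sheaf to be killed by $n$.

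*Step 2: Finite generation.* Take $0\to\mathcal F\to\mathcal E\to\mathcal F'\to0$ with $\mathcal E$ elementary. The exact sequence
$$R^{i-1}(\mathcal F')\to R^i(\mathcal F)\to R^i(\mathcal E)$$
proves finite generation by induction on $i$. Vanishing for $i>3$ follows from $\dim Y_F=3$. This proves C(3).

*Step 3: Torsion sheaves.* Both sides of C(2) commute with filtered colimits. It is therefore enough to treat sheaves of $\mathbb Z/n$-modules, each of which is the union of its constructible subsheaves. Resolving a constructible sheaf by two elementary ones shows that $R^0=H^0_{\text{ét}}$.

It remains to show that $R^i(\mathcal I)=0$ for $i>0$ when $\mathcal I$ is an injective sheaf of $\mathbb Z/n$-modules. A class in $R^i(\mathcal I)$ comes from a constructible $\mathcal F\subseteq\mathcal I$. Embed $\mathcal F$ in an elementary sheaf killed by $n$.

Now enlarge the fields $L$ and the degrees $f$. By Lemma 6.1, and because $H^1(S^1,A)$ dies in a finite cover, we obtain an embedding $\mathcal F\hookrightarrow\mathcal E$ that kills the class. The inclusion $\mathcal F\to\mathcal I$ factors through $\mathcal E$ by injectivity, so the original class is zero. Thus the $R^i$ are the derived functors of $H^0_{\text{ét}}$, which proves C(2). ∎

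*Proof of Corollary D.* The universal coefficient theorem for Steenrod homology, together with (1.1) and (2.1), gives $H_1(Y_F)=\operatorname{Cl}_F$ and a split exact sequence
$$0\to\mu_F\to H_2(Y_F)\to\mathcal O_F^\times/\mu_F\to0.$$

By Minkowski's theorem and Theorem C(1), every principal bundle on $Y_{\mathbb Q}$ with discrete structure group is trivial. Write $Y_{\mathbb Q}$ as an inverse limit of connected compact polyhedra. The universal cover of each term becomes trivial on a later term. Hence the fundamental pro-group is trivial; that is, $Y_{\mathbb Q}$ is 1-UV.

A finite-dimensional 1-UV compactum with finitely generated integral cohomology has the shape of a finite complex [GL]. Here that complex is simply connected, with cohomology $\mathbb Z,0,0,\mathbb Z/2$. It is therefore the Moore space $S^2\cup_2e^3=\Sigma\mathbb{RP}^2$, up to homotopy. ∎

## 7. Looking Further

**Discussion 7.1 (Connected and disconnected).** A theme of [Ng] is that a connected group acts trivially on discrete sets, so ordinary sheaves tend to miss it. Theorem C reflects this: coverings and torsion sheaves recover only the Galois theory of $F$. The identity component of the Weil group nevertheless acts freely on $E$, and its characters survive as Chern classes. These classes supply the free part of $H^2(Y_F,\mathbb Z)$, which is dual to the units.

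The Archimedean and finite places enter the calculation in the same way. Each contributes $U_w^\vee$ to (5.1). They differ only in whether the core of the tube is a point or a circle.

**Discussion 7.2 (Sharpness).** The dimension cannot be lowered, since $H^3=\mu_F^\vee$ is non-zero. Nor can $Y_F$ be replaced by a compact 3-manifold. Such a manifold with finite non-zero $H^3$ is closed and non-orientable. Its Euler characteristic is zero, which forces $H^1\ne0$.

In Lichtenbaum's formulation, the regulator comes from a cup product with real coefficients. We have used the weight map $\lambda$ in its place. We have also not compared $Z_F$ with Clausen's anima beyond their shared purpose. Three further problems remain.

**Problem 7.3.** Can $Z_F$ be replaced by a continuum on which the flow has no fixed or periodic points? Can the resulting space carry a foliation of the kind predicted in [D1]?

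**Problem 7.4.** Does a regular proper arithmetic scheme of dimension $d$ have a corresponding compactum of dimension $2d+1$?

**Problem 7.5.** Is there a canonical choice of $\mathcal Y$, or a construction within geometric logic in the sense of [Ng]?

## References

[B1] G. Bredon, *Sheaf Theory*, 2nd ed., Springer, 1997.

[B2] G. Bredon, *Introduction to Compact Transformation Groups*, Academic Press, 1972.

[CC] A. Connes and C. Consani, *Knots, primes and the adele class space*, preprint, 2024; and *On the Jacobian of $\overline{\operatorname{Spec}\mathbb Z}$*, arXiv:2602.15941.

[Ch] C. Chevalley, *Deux théorèmes d'arithmétique*, J. Math. Soc. Japan 3 (1951), 36–44.

[Cl] D. Clausen, *Weil-Moore anima*, arXiv:2605.11950.

[D1] C. Deninger, *Some analogies between number theory and dynamical systems on foliated spaces*, Proc. ICM 1998, Vol. I, 163–186.

[D2] C. Deninger, *Dynamical systems for arithmetic schemes*, arXiv:1807.06400.

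[E] R. Engelking, *Dimension Theory*, North-Holland, 1978.

[F] M. Flach, *Cohomology of topological groups with applications to the Weil group*, Compositio Math. 144 (2008), 633–656.

[GL] R. Geoghegan and R. C. Lacher, *Compacta with the shape of finite complexes*, Fund. Math. 92 (1976), 25–27.

[KS] R. Kucharczyk and P. Scholze, *Topological realisations of absolute Galois groups*, arXiv:1609.04717.

[L] S. Lichtenbaum, *The Weil-étale topology for number rings*, Ann. of Math. 170 (2009), 657–683.

[M1] B. Morin, *On the Weil-étale cohomology of number fields*, arXiv:1006.0521.

[M2] B. Morin, *Sur l'analogie entre le système dynamique de Deninger et le topos Weil-étale*, arXiv:1006.0527.

[Moo] C. C. Moore, *Group extensions and cohomology for locally compact groups III*, Trans. Amer. Math. Soc. 221 (1976), 1–33.

[Mor] M. Morishita, *Knots and Primes*, Springer, 2012.

[Ng] M. Ng, *The Archimedean place is a blurred interval at infinity*, arXiv preprint, September 2026.

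[R] C. S. Rajan, *On the vanishing of the measurable Schur cohomology groups of Weil groups*, Compositio Math. 140 (2004), 84–98.

[T] J. Tate, *Number theoretic background*, Proc. Sympos. Pure Math. 33, Part 2 (1979), 3–26.

[Wi] D. Wigner, *Algebraic cohomology of topological groups*, Trans. Amer. Math. Soc. 178 (1973), 83–93.
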